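\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}\def\K{\mathbb K}\def\A{\mathbb A}\def\F{\mathbb F}
\def\DD{\mathcal D}\def\cA{\mathcal A}\def\JJ{\mathcal J}
\def\OO{\mathcal O}\def\cS{\mathcal S}
\def\CFL{\mathcal{CFL}}\def\HFK{\widehat{\operatorname{HFK}}}
\def\x{\mathbf x}\def\y{\mathbf y}\def\e{\mathbf e}\def\m{\mathfrak m}
\def\ii{\mathsf i}\def\pp{\mathsf p}\def\hh{\mathsf h}
\def\ep{\varepsilon}\def\ul{\underline}\def\ol{\overline}
\DeclareMathOperator{\Cl}{Cl}\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ev}{ev}

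\title{A spanning tree model for the full link Floer complex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a spanning tree model for the full link Floer complex over the integers. Its differential is given in closed form, is at most quadratic in the variables $U_i,V_i$, and connects distinct trees only when they differ by one exchange of edges. The Alexander multigrading is read off from the eigenvalues of an explicit chain map. This extends a theorem of Baldwin and Levine, whose model computes the $\delta$-graded hat theory modulo $2$. We also show that, in general, no model with such arrows has one generator per tree and Kauffman's Alexander grading.
\end{abstract}

\maketitle

\section{Introduction}

Link Floer homology \cite{OSzKnot,OSzLink,Ras} assigns to an oriented link $L=L_1\cup\dots\cup L_l$ in $S^3$ a chain complex $\CFL(L)$ over $\Z[U_1,V_1,\dots,U_l,V_l]$. We take its signs from grid diagrams \cite{MOST}. The complex has Alexander gradings $A=(A_1,\dots,A_l)$, which the differential preserves, and a $\delta$-grading, which it raises by one. Each variable has $\delta$-degree one, while $U_i$ lowers and $V_i$ raises $A_i$ by one. For a knot, setting $U=V=0$ gives $\HFK$. Its Alexander grading detects the genus and fiberedness, and the terms involving $U$ and $V$ give concordance invariants such as $\tau$ and $\Upsilon$.

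Let $\DD$ be a connected diagram of $L$ with $n\ge1$ crossings. The Alexander polynomial is a sum over the spanning trees of the black graph of $\DD$ \cite{Kau}, and for a knot these trees generate a Floer complex \cite{OSzAlt}. Baldwin and Levine \cite{BL} found a spanning tree complex whose differential is given by a formula. It has a vector space of dimension $2^{2n-1}$ for each tree, and it computes a stabilization of $\HFK(L;\Z/2)$ with the $\delta$-grading alone. They asked for a refinement that sees the bigrading, and named the absence of the bigrading and of the minus theory as the main drawback of their model. We supply both, together with the rest of $\CFL(L)$ and integer coefficients.

Let $\K$ be obtained from the polynomial ring over $\Z$ in $\ep_{j,1},\ep_{j,2}$ ($1\le j\le n$) and $t_1,\dots,t_l$ by inverting every polynomial whose coefficients have no common factor. This is a principal ideal domain, faithfully flat over $\Z$, whose residue fields are the rational function fields $\K/p$. In Section \ref{sec:def} we define a free module $C(\DD)$ over $\K[U_1,V_1,\dots,U_l,V_l]$, with one summand for each spanning tree, and two endomorphisms $\partial$ and $\cA$ of it. Let $m_i$ be the number of edges of $\DD$ on $L_i$. Let $Y_i$ be free abelian on two generators of $\delta$-degree zero, the second lower by one in $A_i$. Write $t^A$ for the operator that multiplies a homogeneous element by $\prod t_i^{A_i}$.

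\begin{theorem}\label{thm:main}
The map $\partial$ is a differential and $\cA$ is a chain map. There is a homotopy equivalence of relatively $\delta$-graded complexes over $\K[U_1,V_1,\dots,U_l,V_l]$,
\[
\Phi\colon C(\DD)\longrightarrow \CFL(L)\otimes\bigotimes_{i=1}^l Y_i^{\otimes(m_i-1)}\otimes\K^{2^n},
\]
such that $\Phi\cA\simeq t^{A+\mathbf a_0}\Phi$ for a constant $\mathbf a_0$. Modulo $2$, the model has a quotient of rank $2^{2n-1}$ per tree for which the same holds with $\K/2$ in place of $\K^{2^n}$.
\end{theorem}

In particular, when all $U_i$ and $V_i$ are set to zero, the eigenspaces of $\cA$ on homology are the Alexander summands of the stabilized integral link Floer homology. Over a field we obtain a multigraded complex.

\begin{corollary}\label{cor:graded}
Let $\F$ be $\K/p$ or the fraction field of $\K$. Let $C_{\mathbf a}\subset C(\DD)\otimes\F$ be the generalized eigenspace of $\cA$ with eigenvalue $t^{\mathbf a}$. Then $C(\DD)\otimes\F$ is the direct sum of a contractible complex and $\bigoplus_{\mathbf a\in\Z^l}C_{\mathbf a}$. Up to an overall shift, the latter is multigraded homotopy equivalent to $\CFL(L)\otimes\bigotimes_i Y_i^{\otimes(m_i-1)}\otimes\F^{2^n}$.
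\end{corollary}

The shifts lose no information. The absolute Alexander gradings are fixed by the symmetry of the hat theory, and the absolute Maslov grading by the homology at $U_i=0$, $V_i=1$.

Several other combinatorial models are known. Grid diagrams compute all of $\CFL(L)$, with factorially many generators \cite{MOS,MOST}. The singular cube of Ozsv\'ath and Szab\'o computes $\operatorname{HFK}^-$ from a braid \cite{OSzCube}. Their bordered theory gives a bigraded complex with one generator per spanning tree, whose differential is computed by an iterated tensor product; it is identified in \cite{OSzMatch} with the knot Floer complex over $(\Z/2)[U,V]/(UV)$. As for unoriented resolutions, Wong \cite{Wong} lifted Manolescu's skein triangle \cite{Man} to $\Z$ and iterated it modulo $2$, and Nahm \cite{Nahm1,Nahm2} constructed a triangle and a cube for the theory with $U=V$, modulo $2$. We know of no earlier spanning tree differential in closed form that computes the Alexander grading, the minus theory, or the integral theory.

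The obstacle to an unoriented cube for $\CFL$ is that a crossing and its resolutions give matrix factorizations of three different polynomials. We get around this by allowing arrows to run backwards through the cube. The cube is then obtained from the original complex by a change of basis, and one Clifford generator per crossing makes this work with signs. The Alexander grading is the monodromy of a family of such changes of basis.

We rely on several ideas of others. From \cite{BL} come the twisting that kills disconnected resolutions, the use of $\delta$ to exclude long arrows, the determination of maps by basepoint actions, and the rank argument for their nonvanishing. Our local factorizations are signed forms of Zibrowius's peculiar modules \cite{Zib}, with which he reproved the skein triangle. Curved link Floer complexes appear in \cite{Zem}, and Clifford actions on link Floer homology in \cite{BLS}. The maps that make up $\cA$ are analogues of Jaeger's isomorphisms \cite{Jae}, which slide weights past crossings in twisted Khovanov homology.

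Our model has many generators per tree, and $\cA$ mixes different trees. One might hope to remove both features and keep the simple pattern of arrows. The direct form of this hope is false.

\begin{proposition}\label{prop:nogo}
There is an eight-crossing diagram of the unknot with the following property, for every choice of marked edge and field. If a differential on the span of the Kauffman states preserves their Alexander grading, and connects only trees that differ by one exchange, then its homology has dimension at least three.
\end{proposition}

\subsection*{Organization}
Section \ref{sec:def} defines $C(\DD)$, $\partial$ and $\cA$. Sections \ref{sec:back} and \ref{sec:unlinks} treat weighted grid complexes. Section \ref{sec:cube} builds the cube, and Section \ref{sec:gradings} reduces it to spanning trees. We compute the differential in Section \ref{sec:diff} and the Alexander operator in Section \ref{sec:alex}, which completes the proofs of Theorem \ref{thm:main} and Corollary \ref{cor:graded}. Section \ref{sec:nogo} proves Proposition \ref{prop:nogo}.

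\section{Definition of the complex}\label{sec:def}

Color the regions of $\DD$ black and white with the unbounded region white. Direct each edge so that black lies to its left; this direction is unrelated to the orientation of $L$. Give the edge $e$ a variable $x_e$ at its tail and $y_e$ at its head, and let $R$ be the polynomial ring over $\K$ in these variables.

At each crossing, number the half-edges $1,2,3,4$ counterclockwise, so that $1$ and $3$ are tails. Call their edges $e_1,\dots,e_4$ and their variables $u_1,\dots,u_4$. The crossing has \emph{type A} if the strand $13$ is on top, and \emph{type B} otherwise. Omitting the index of the crossing, put
\[
\ep_3=\ep_1^{-1},\quad \ep_4=\ep_2^{-1},\quad v_i=\ep_iu_i,\quad s=v_1+v_2+v_3+v_4,\quad \lambda=-\ep_1\ep_2,\quad \mu=-\ep_2\ep_3 .
\]

For a set $I$ of crossings, the resolution $\DD_I$ has arcs $23$ and $41$ at crossings in $I$, and arcs $21$ and $43$ at the others. It is connected exactly when $I$ is a spanning tree of the black graph. The \emph{holonomy} of $\DD_I$ at $j$ is $\mu_j$ if $j\in I$, and $\lambda_j$ otherwise. Set
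\[
W_I=\sum_e x_ey_e-\sum_{j\notin I}(\lambda u_1u_2+\lambda^{-1}u_3u_4)-\sum_{j\in I}(\mu u_2u_3+\mu^{-1}u_1u_4).
\]
Thus each arc carries a factor $\lambda^{\pm1}$ or $\mu^{\pm1}$. Let $w_C$ be the product of these factors along a circle $C$. If $\DD_J$ has two circles, their products are mutually inverse, and we write $w_J$ for either one.

\subsection{The summands}
Let $\Lambda$ be the exterior algebra on the linear forms in the $x_e$. Write $\ul f$ for exterior multiplication by a form $f$, and $\iota_\kappa$ for contraction with a vector $\kappa$. The operator
\begin{equation}\label{eq:Gamma}
\Gamma_I=\iota_x+\sum_e y_e\,\ul{\partial W_I/\partial y_e}
\end{equation}
on $\Lambda\otimes R$ is linear in the variables and squares to $W_I$. We write $\Gamma_I(\rho)$ for its value at a vector $\rho=(x_e,y_e)_e$.

For a tree $T$, the forms $\partial W_T/\partial y_e$ vanish on a line. It is spanned by a vector $\kappa=\kappa_T$ with unit coordinates, found by following $\DD_T$ and dividing by the factor of each arc. Our formulas will not depend on the scale of $\kappa$. Let $S_T=\ker\iota_\kappa\subset\Lambda$. This is the exterior algebra on the forms vanishing at $\kappa$, and $\Gamma_T$ preserves $S_T\otimes R$.

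Let $\Cl$ be generated by anticommuting odd elements $\eta_1,\dots,\eta_n$ with $\eta_j^2=1$. Tensor products and commutators follow the Koszul sign rule throughout. Put
\[
C_R(\DD)=\bigoplus_T \Cl\otimes S_T\otimes R .
\]
The module $\Cl\otimes S_T$ lies in $\delta$-degree half the \emph{height} of $T$. The height of a set of crossings counts the type A crossings in it and the type B crossings not in it.

\subsection{The differential}
A \emph{step} at $j$ either adds $j$ to $I$ or removes it. If the two resolutions at $j$ have holonomies $\lambda$ and $\mu$, the \emph{form} $\ell$ of the step and its operator are
\begin{equation}\label{eq:steps}
\begin{aligned}
\text{adding:}&\quad \ell=\lambda u_1-\mu u_3, & \hat F&=1-\ep_4\,\eta\,\ul\ell,\\
\text{removing:}&\quad \ell=\mu u_3-\lambda u_1, & \hat E&=-\ep_2+\eta\,\ul\ell .
\end{aligned}
\end{equation}
A step is \emph{forward} if it raises the height. Let $\hat Z_j$ be the operator in \eqref{eq:steps} for a forward step, and $-s_j$ times that operator for a backward step. If a step goes from $J$ to a tree $T'$, then $\ell(\kappa_{T'})$ is a signed monomial times $1-w_J$.

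An \emph{exchange} turns a tree $T$ into a tree $T'$ by adding a crossing $a$ and removing another, $r$. Write $\kappa'=\kappa_{T'}$. The resolution $\DD_{T\cup a}$ consists of two nested circles. Using the data at $a$, set
\begin{equation}\label{eq:c}
\nu=\begin{cases}-\lambda u_1(\kappa')&\text{if $e_1$ lies on the inner circle,}\\ -\mu u_3(\kappa')&\text{if $e_3$ does,}\end{cases}
\qquad c_{T,T'}=\frac{\nu}{\ell_a(\kappa')\,\ell_r(\kappa')} .
\end{equation}

Next, cut $\DD_T$ at a crossing $j$ into two arcs, beginning with $e_1$ and $e_3$. Take $(x_e,y_e)=(\kappa_e,0)$ on the first arc and $(0,\kappa_{e_1}\kappa_{e_3}/\kappa_e)$ on the second, and divide by $(v_1-v_3)(\kappa)$. Call the resulting vector $\rho_j$. Let $\omega_j$ be $v_2+v_3$ if $j\notin T$, and $v_1+v_2$ if $j\in T$.

\begin{definition}
The nonzero components of $\partial$ are
\begin{align}
\partial_{T,T}&=\Gamma_T+\sum_j\Big(\omega_j\eta_j-s_j\big(\Gamma_T(\rho_j)+\omega_j(\rho_j)\eta_j\big)\Big),\label{eq:diag}\\
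\partial_{T,T'}&=c_{T,T'}\;\iota_{\kappa'}\hat Z_a\hat Z_r\qquad\text{for each exchange from $T$ to $T'$.}\label{eq:off}
\end{align}
To obtain $C(\DD)$ from $C_R(\DD)$, send the variable of a half-edge of $L_i$ to $U_i$ if $L_i$ is oriented away from the crossing there, and to $V_i$ otherwise. The quotient in Theorem \ref{thm:main} is given by reducing modulo $2$ and setting every $\eta_j=1$.
\end{definition}

\subsection{The Alexander operator}
Suppose $\ep'$ differs from $\ep$ only at the crossing $j$, where $\ep_1'=\alpha\ep_1$ and $\ep_2'=\beta\ep_2$. We define a map $\JJ$ from the module with parameters $\ep$ to the one with parameters $\ep'$. Vectors $\kappa'$ now refer to $\ep'$. The \emph{transport step} is the backward step at $j$ whose initial holonomy comes from $\ep$ and whose final holonomy comes from $\ep'$. In terms of its form $\ell$, its operator is
\[
\hat K=(1-\alpha)\,\ul\ell+\alpha\ep_2(1-\beta)\,\eta\quad\text{(type A)},\qquad
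\hat K=(1-\alpha)\ep_4\,\ul\ell-(1-\beta)\,\eta\quad\text{(type B)}.
\]
For an exchange made of the transport step and a step at $k\neq j$, put
\begin{equation}\label{eq:Joff}
\JJ_{T,T'}=-c_{T,T'}\;\iota_{\kappa'}\hat Z_k\hat K ,
\end{equation}
where \eqref{eq:c} is computed from the holonomies of these two steps.

There is also one path from $T$ to itself made of the transport step and the forward step at $j$. The forward step uses $\ep$ if it comes first, and $\ep'$ if it comes second. Let $\ell_{(1)},\ell_{(2)}$ be the forms of the two steps in order, and $\hat Z_{(1)},\hat Z_{(2)}$ their operators. Let $\tau,\tau'$ be the old and new holonomies of $T$ at $j$. Let $\tau^*=\tau$ if $j\notin T$ and $e_1$ lies on the inner circle of $\DD_{T\cup j}$, and let $\tau^*=\tau'$ otherwise. Put
\begin{equation}\label{eq:Jdiag}
\JJ_{T,T}=-\frac{\tau^*}{(\tau'-\tau)\,\ell_{(2)}(\kappa')}\;\iota_{\kappa'}\hat Z_{(2)}\hat Z_{(1)} .
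\end{equation}
The other components of $\JJ$ are zero.

For a variable $u$, let $t_u=t_i^{-1}$ if $u\mapsto U_i$, and $t_u=t_i$ if $u\mapsto V_i$. Let $\Sigma$ be the $\K$-linear map that substitutes $t_uu$ for $u$, both in $R$ and in $\Lambda$. It carries the module with parameters $\ep$ to the one with parameters $t\ep=(t_{u_i}\ep_i)$.

\begin{definition}
Change $t\ep$ back to $\ep$, one of the $2n$ parameters at a time, and let $\JJ_1,\dots,\JJ_{2n}$ be the corresponding maps. Then $\cA=\JJ_{2n}\cdots\JJ_1\Sigma$.
\end{definition}

Each of these changes has $\tau'/\tau=t_i^{\pm1}$, so all denominators above are units in $\K$.

\begin{example}
Let $\DD$ have one crossing, of type A, and edges $1\to4$ and $3\to2$. Suppose the first edge is the inner loop, and orient the knot along it. The only tree is $T=\emptyset$, and $S_T$ has basis $1$, $f=v_3-\mu v_1$. The differential of $C(\DD)$ is zero. On the span of $1$ and $\eta f$,
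\[
\cA=\frac1{t(1-\mu)}\begin{pmatrix}1-t\mu&\mu(t-1)\\1-t&t-\mu\end{pmatrix}.
\]
The eigenvalues are $1$ and $t^{-1}$, corresponding to the two generators of $Y_1$.
\end{example}

All these definitions make sense after the edges are subdivided. A bivalent vertex from $e$ to $e'$ contributes $-y_ex_{e'}$ to $W_I$.

\section{Background on grid complexes}\label{sec:back}

From now on $R$ is a polynomial ring over a coefficient ring $\A$, and a bar denotes reduction modulo the variables. A \emph{factorization} of $W\in R$ is a free $\Z/2$-graded module with an odd endomorphism $d$ such that $d^2=W$. Chain maps and homotopies are defined as for complexes. Our factorizations are also $\delta$-graded, bounded below, and of finite rank over $\A$ in each degree. The usual cancellation lemma applies to them.

\begin{lemma}\label{lem:cancel}
Write $d=d_0+d_1$ with $d_0^2=0$. Suppose $\ii,\pp,\hh$ satisfy
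\[
\pp\ii=1,\qquad 1-\ii\pp=[d_0,\hh],\qquad d_0\ii=\pp d_0=\hh\ii=\pp\hh=\hh^2=0,
\]
and that $\hh d_1$ is locally nilpotent. Then $\pp d_1(1+\hh d_1)^{-1}\ii$ squares to $W$, and the maps $\ii_\infty=(1+\hh d_1)^{-1}\ii$ and $\pp_\infty=\pp(1+d_1\hh)^{-1}$ are inverse homotopy equivalences.
\end{lemma}

\begin{proof}
The map $k=(1+\hh d_1)^{-1}\hh$ satisfies $k^2=0$ and $kdk=k$. Since $d^2$ is central, $[d,k]$ is a null-homotopic idempotent chain map. Both $1-[d,k]$ and $\ii_\infty\pp_\infty$ vanish on the images of $\hh$ and $d\hh$, and they agree on the complementary image of $\ii$. They are therefore equal, and $\pp_\infty\ii_\infty=1$.
\end{proof}

Consider a grid diagram of size $M$. Rows run from $O$ to $X$, and vertical segments pass over horizontal ones. Give each marking its own variable, and give each square a \emph{weight} in $\A^\times$. The module $G$ is free on the grid states. Its endomorphism $d$ counts empty rectangles, with the signs of \cite{MOST}, each multiplied by the weights and variables that it covers. Only thin annuli survive in $d^2$. Hence $G$ is a factorization of the sum of the products along rows minus the sum of the products along columns.

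Suppose all weights are $1$. Set the $X$ variables on $L_i$ equal to $V_i$, and call one of its $O$ variables $U_i$. The result, regarded over $\Z[U_1,V_1,\dots,U_l,V_l]$, is $\CFL(L)$. It is the Rees complex of the filtered link invariant of \cite[Theorem 1.2]{MOST}.

Let $\x^-$ be the state at the southwest corners of the $X$'s. Let $\gr$ be the Maslov grading with respect to the $X$'s, normalized by $\gr(\x^-)=0$. The $X$ variables have $\gr=-2$ and the $O$ variables have $\gr=0$. Each rectangle contributes a term of $d$ of degree $(\gr,\delta,A)=(-1,1,0)$. This determines the relative gradings and shows that $\gr+\delta+\sum A_i$ is constant. We use three standard facts about grids with weights $1$.

\begin{enumerate}
\item[(G1)] For the $k$-component unlink, $H(\ol G)$ is free abelian of rank $2^{M-1}$. It is the tensor product of $k-1$ groups with generators in degrees $(\gr,A)=(0,0),(1,0)$, and $M-k$ groups with generators in degrees $(0,0),(1,-\e_i)$ for various coordinate vectors $\e_i$. This is the link Floer homology of the unlink with extra basepoints; see \cite{MOST,OSzLink,Sar}.
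\item[(G2)] If a component $C$ occupies $M_C$ rows and has winding number function $\operatorname{wind}_C$, then
\[
A_C(\x)=-\sum_{z\in\x}\operatorname{wind}_C(z)+\frac18\sum_z\operatorname{wind}_C(z)-\frac{M_C-1}2,
\]
where the second sum runs over the four corners of every marked square \cite{MOS}.
\item[(G3)] For a knot, $\x^-$ is a cycle with nonzero homology class when the $X$ variables are set to zero \cite[Theorem 1.5]{OST}.
\end{enumerate}

\section{Unknots and unlinks}\label{sec:unlinks}

For a component $C$ of a weighted grid, let $w_C$ be the product of the weights in its columns divided by the product of the weights in its rows. The product of all the $w_C$ is $1$.

\begin{lemma}\label{lem:gauge}
If every $w_C$ is $1$, then rescaling the variables and the states by units makes all weights equal to $1$.
\end{lemma}

\begin{proof}
Rescaling a variable changes the weight of its square. Following each component, we can thereby make the product along each row and column equal to $1$. The weights are then the multiplicative mixed second differences of a function on the lattice points of the torus. Rescale each state by the product of the values of this function at its points.
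\end{proof}

The part of $d$ that is linear in the variables induces operators $\Gamma(\rho)$ on $H(\ol G)$. They preserve $\delta$ and satisfy $\Gamma(\rho)^2=W(\rho)$.

\begin{proposition}\label{prop:unknot}
For a weighted grid of the unknot, $H(\ol G)$ is free of rank $2^{M-1}$ and lies in one $\delta$-degree. The $\Gamma(\rho)$ generate its endomorphism algebra and vanish on the radical of $W$.

Call the $O$ variables $x_e$ and the $X$ variables $y_e$. A generator $z$ in degree $\gr=0$ identifies $H(\ol G)$ with the exterior algebra on the span of the forms $\partial W/\partial y_e$. Under this identification $z=1$, $\gr$ is the exterior degree, and $\Gamma$ is given by \eqref{eq:Gamma}.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:gauge} we may assume $W=\sum y_e(x_e-x_{e+1})$, and (G1) gives the first sentence. A complement of the radical is hyperbolic of rank $2M-2$, so its Clifford algebra is a matrix algebra of size $2^{M-1}$. By rank, $H(\ol G)$ is the standard module. A radical vector acts by an operator anticommuting with the generators, hence by a multiple of the parity operator. Being odd, it acts by zero. Finally, $x$-vectors lower $\gr$ and so kill $z$, while $y$-vectors raise $\gr$ and generate the module from $z$.
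\end{proof}

\begin{proposition}\label{prop:unlink}
Consider a weighted grid of an unlink, over a field.
\begin{enumerate}
\item If every $w_C$ is $1$, then $\dim H(\ol G)=2^{M-1}$.
\item If no $w_C$ is $1$, then $2^M$ divides the dimension of $H(\ol G)$ in each $\delta$-degree.
\item If, in addition to the hypothesis of \textup{(2)}, the weights are Laurent monomials in algebraically independent elements, then $H(\ol G)=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) follows from Lemma \ref{lem:gauge} and (G1). The form $W$ pairs the $O$ variables with the $X$ variables, with determinant a unit times $\prod(1-w_C)$. In (2) its Clifford algebra is therefore a matrix algebra of size $2^M$. In (3), specializing the independent elements to $1$ can only increase the dimension of the homology. That dimension is thus at most $2^{M-1}$, and it vanishes by (2).
\end{proof}

\section{A cube of resolutions for \texorpdfstring{$\CFL$}{CFL}}\label{sec:cube}

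\subsection{One grid for all resolutions}
Make $\DD$ rectilinear by a planar isotopy, as follows. Each crossing occupies two adjacent columns and four consecutive rows. Its half-edges $1,2,3,4$ leave to the right, in that order from the bottom. The edges are drawn in general position and avoid these rows and columns except to cross them. The rows of the resulting grid are the edges of a subdivision of $\DD$. We use this subdivision until the end of Section \ref{sec:alex}.

The local picture depends on which two markings lie in the right-hand column. The pairs $13$ and $24$ give crossings of types A and B. The pairs $12$ and $23$ give the resolutions with $j\notin I$ and $j\in I$, without crossings. In a complete resolution we regard the tails $x_e$ as $O$'s and the heads $y_e$ as $X$'s. The positions of the $X$'s, and hence $\x^-$ and $\gr$, do not depend on $I$.

At each crossing introduce the ring $\cS=R[p_1,q_1,\dots,p_4,q_4]/(p_iq_i-u_i)$. In row $i$, replace the marking by $p_i$ in the right column and $q_i$ in the left. Put $P=p_1p_2p_3p_4$ and $Q=q_1q_2q_3q_4$. Counting rectangles gives a factorization of
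\[
\sum_ex_ey_e-\sum_{\text{bivalent}}y_ex_{e'}-\sum_j(P_j+Q_j).
\]
Grade $\cS$ by $\Z^4$, giving $p_i$ \emph{charge} $\e_{i+1}-\e_i$ and $q_i$ the opposite charge, with indices modulo $4$. For a state $\x$, let $i_j(\x)=i$ if its point on the middle vertical circle of the crossing $j$ lies cyclically between the rows $i-1$ and $i$.

Suppose each crossing is given a charge-graded factorization $N_j$ over $\cS$, of $P+Q$ minus an element of $R$. Define
\[
G(N_1,\dots,N_n)=\bigoplus_{\x}\ \x\otimes\bigotimes_j (N_j)_{\e_{i_j(\x)}},
\]
with tensor products over $R$. A rectangle from $\x$ to $\y$ has charge $\e_{i_j(\y)}-\e_{i_j(\x)}$ at $j$. So the rectangle count and the differentials of the $N_j$ make this a factorization over $R$. It is functorial in each $N_j$, and maps at different crossings supercommute exactly.

\subsection{The local factorizations}
Let $N^0$ have an even generator $1$ of charge $\e_3$ and an odd generator $\theta$ of charge $\e_1$. Let $N^1$ have such generators of charges $\e_4$ and $\e_2$. For arbitrary units $\lambda,\mu$, put
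\begin{align*}
N^0:&\quad d\theta=p_3p_4-\lambda q_1q_2, & d1&=(p_1p_2-\lambda^{-1}q_3q_4)\theta,\\
N^1:&\quad d\theta=p_4p_1-\mu q_2q_3, & d1&=(p_2p_3-\mu^{-1}q_4q_1)\theta .
\end{align*}
Let $C_I$ be the factorization of $W_I$ obtained by using $N^1$ at crossings in $I$ and $N^0$ elsewhere. To each step we associate two maps:
\[
\begin{array}{c|cc|cc}
&\Theta1&\Theta\theta&\Theta'1&\Theta'\theta\\\hline
N^0\to N^1&\mu q_3&\lambda q_1\theta&-p_2\theta&p_4\\
N^1\to N^0&p_3&p_1\theta&-(\lambda\mu)^{-1}q_4\theta&q_2
\end{array}
\]
Put $\ell'=u_2-(\lambda\mu)^{-1}u_4$. The step increases $W_I$ by $\ell\ell'$, and direct multiplication gives
\begin{equation}\label{eq:Theta}
[d,\Theta]=\ell\,\Theta',\qquad [d,\Theta']=\ell'\,\Theta .
\end{equation}

Now take generators $b_i$ of charge $\e_i$, with $b_1,b_3$ odd and $b_2,b_4$ even. Define operators, zero on the unlisted generators, by
\begin{align*}
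Fb_1&=q_1b_2+p_4b_4,& Eb_2&=\ep_1p_1b_1+\ep_2q_2b_3,\\
Fb_3&=p_2b_2+q_3b_4,& Eb_4&=\ep_4q_4b_1+\ep_3p_3b_3 .
\end{align*}
Each of the two blocks of $H=EF+FE$ has trace $s$ and determinant $u_1u_3+u_2u_4-P-Q$. By the Cayley--Hamilton theorem,
\[
d^A=F+(H-s)E\qquad\text{and}\qquad d^B=E+(H-s)F
\]
square to $P+Q-u_1u_3-u_2u_4$. Call these factorizations $N^A$ and $N^B$. As a $2\times2$ matrix, $(H-s)E=(q_2q_4-p_1p_3)\operatorname{adj}F$, so $N^A$ does not depend on $\ep$.

\begin{lemma}\label{lem:ev}
If each $N_j$ is one of $N^0,N^1,N^A,N^B$, there is a homotopy equivalence $\ev$ from $G(N_1,\dots,N_n)$ to the grid factorization of the corresponding partial resolution. Its weights are $1$, except for $\lambda$ on the marking $1$ of each $N^0$, $\mu$ on the marking $3$ of each $N^1$, and their inverses immediately to the left.
\end{lemma}

\begin{proof}
Evaluate according to the following table, with $q_i=u_i/p_i$ and unlisted generators sent to zero.
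\[
\begin{array}{c|c|l}
&(p_1,p_2,p_3,p_4)&\\\hline
N^0&(\lambda u_1,u_2,1,1)&1\mapsto1\\
N^1&(1,u_2,\mu u_3,1)&1\mapsto1\\
N^A&(u_1,1,u_3,1)&b_2\mapsto1,\ b_4\mapsto-1\\
N^B&(1,u_2,1,u_4)&b_1\mapsto1,\ b_3\mapsto-\ep_1\ep_4
\end{array}
\]
The last map is odd, which only shifts the parity. Let $N'$ be the $\cS$-span of the unlisted generators. Evaluation kills $N'\oplus dN'$. This submodule has an $\cS$-linear contraction, because $d$ is injective on $N'$.

Modulo $N'\oplus dN'$, the relations $p_iq_i=u_i$ reduce the part of charge $\e_i$ to the $R$-span of one monomial, which evaluates to a unit. For $N^0$ these monomials are $p_3p_4,q_2,1,p_3$, and for $N^A$ they are $q_1b_2,b_2,p_2b_2,b_4$. The other cases follow by rotating the indices. Thus evaluation at one crossing is an $R$-split surjection with contractible kernel. Apply it at each crossing in turn.
\end{proof}

Give $p_i,q_i$ the $\delta$-degree $\frac12$, and give $1,\theta$ the $\delta$-degree zero. The states can be graded so that all rectangles have degree one. Indeed, this is so when $p_1,q_2,p_3,q_4$ have degree one and the other four have degree zero, and the two conventions differ by a linear function of the charge. Extend $\gr$ to $C_I$ by giving $p_2,q_4$ degree $-2$, the other $p_i,q_i$ and $1$ degree zero, and $\theta$ degree one. Then $\Theta$ and $\Theta'$ have degrees $(\gr,\delta)=(0,\frac12)$ and $(-1,\frac12)$.

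\subsection{Construction of the cube}
Adjoin an odd element $\xi$ with $\xi^2=1$ at each crossing. Put $g=1-\xi E$ in type A and $g=1-\xi F$ in type B. Since $E^2=F^2=0$,
\begin{equation}\label{eq:conj}
g^{-1}d^Ag=\xi H+F-sE,\qquad g^{-1}d^Bg=\xi H+E-sF .
\end{equation}
Identify $\Cl(\xi)\otimes\langle b_1,\dots,b_4\rangle$ with $\Cl(\eta)\otimes(N^0\oplus N^1)$ by
\begin{equation}\label{eq:basis}
\begin{array}{c|cccc}
&1&\theta&\eta1&\eta\theta\\\hline
N^0&\ep_3\xi b_3&b_1&\ep_3b_3&-\xi b_1\\
N^1&b_4&\ep_3\xi b_2&-\xi b_4&\ep_3b_2
\end{array}
\end{equation}
Let $\Pi$ be the projection onto $\theta\in N^0$ and $1\in N^1$. With $\lambda,\mu,\omega$ as in Section \ref{sec:def}, substitution gives
\begin{equation}\label{eq:local}
\xi H=d+\omega\eta-s\eta\Pi,\qquad F=\Theta'-\ep_4\eta\Theta,\qquad E=-\ep_2\Theta'+\eta\Theta .
\end{equation}

\begin{proposition}\label{prop:cube}
Let $G$ be the grid factorization of $L$ with weights $1$. Then $\Psi=\ev\circ\prod_jg_j$ is a homotopy equivalence from $\bigoplus_I\Cl\otimes C_I$ to $\Cl\otimes G$. Here the differential of the cube is the sum of the differentials of the $C_I$, the terms $\omega_j\eta_j-s_j\eta_j\Pi_j$, and a map $Z_j$ for each step. The map $Z_j$ is $F$ for an adding step and $E$ for a removing step, multiplied by $-s_j$ if the step is backward. The equivalence preserves the relative $\delta$-grading once $C_I$ is shifted by half the height of $I$.
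\end{proposition}

\begin{proof}
Combine Lemma \ref{lem:ev} with \eqref{eq:conj} and \eqref{eq:local}. After the shift, $g$ has degree zero and every term of the differential has degree one.
\end{proof}

The same statement holds for a partial resolution, with a cube over its remaining crossings and arbitrary holonomies at the others.

\section{On gradings}\label{sec:gradings}

Let $\x_I\in C_I$ be $\x^-$ tensored with $q_2\cdot1$ in each $N^0$ and $\mu q_2q_3\cdot1$ in each $N^1$. Then $\ev(\x_I)=\x^-$, and $\x_I$ is a cycle when $y=0$. From the definition of $\Theta$,
\begin{equation}\label{eq:Thetax}
\Theta\x_I=\x_{I\cup j},\qquad \Theta\x_{I\cup j}=\mu u_3\,\x_I\qquad(j\notin I).
\end{equation}
Let $\m_I$ be the product of the $x_e$ over the rows $e$ whose $X$ has its southwest corner in a black region of $\DD_I$. Adding $j$ changes the color of exactly one such corner, that of the marking $2$, from white to black. Hence
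\begin{equation}\label{eq:m}
\m_{I\cup j}=x_{e_2}\m_I .
\end{equation}

\begin{lemma}\label{lem:A}
For a circle $C$ of $\DD_I$, the number $-A_C(\x_I)$ is the degree of $\m_I$ in the variables of $C$, less one if $C$ is clockwise.
\end{lemma}

\begin{proof}
Apply (G2). The contributions of each other circle cancel, since $\operatorname{wind}_C$ is constant near it. Let $\sigma=\pm1$ be the winding number inside $C$. There are $M_C+2$ convex and $M_C-2$ concave corners on $C$, so the middle term is $\sigma(M_C-1)/2$. Suppose $k$ of the $X$'s on $C$ have their southwest corner on the left, or black, side. Then $A_C=-k$ if $\sigma=1$, and $A_C=(M_C-k)-(M_C-1)$ if $\sigma=-1$.
\end{proof}

For a tree $T$, the circles of $\DD_T$ and $\DD_{T\setminus r}$ are counterclockwise. In $\DD_{T\cup a}$ only the inner circle is clockwise. For these resolutions, with trivial weights, let $z_I$ be the generator with $(\gr,A)=(0,0)$ in (G1). Before the height shift, $\delta(\x_I)=|I|/2$ and $\deg\m_I=|I|$, up to constants. Also $\delta(z_I)=\delta(\x_I)+\sum_C A_C(\x_I)$. All trees have the same cardinality, so we may normalize $\delta$ to obtain
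\begin{equation}\label{eq:deltaz}
\delta(z_T)=0\ \text{ for every tree},\qquad \delta(z_J)=\tfrac12\ \text{ whenever $\DD_J$ has two circles}.
\end{equation}

We next fix the scale of $z_T$ when the holonomies are indeterminates over $\Z$. By Lemma \ref{lem:cancel} and Proposition \ref{prop:unknot}, $C_T$ is equivalent to $(S_T\otimes R,\Gamma_T)$. At $y=0$ this is the Koszul resolution of the ring of functions on the line through $\kappa_T$. By Lemmas \ref{lem:gauge} and \ref{lem:A} and (G3), there is a unique choice of the generator $z_T$ such that
\begin{equation}\label{eq:norm}
[\x_T]=k_T\,\m_T\,z_T\qquad\text{with $k_T$ a positive integer.}
\end{equation}
We use this choice, and its specializations, to identify $H(\ol C_T)$ with $S_T$.

Over $\K$, the complex $\ol C_I$ is contractible for every disconnected $\DD_I$. Indeed, each circle meets another at some crossing, so no $w_C$ is $1$, and Proposition \ref{prop:unlink}(3) applies over every $\K/p$. Apply Lemma \ref{lem:cancel} to the cube, with $d_0$ the sum of the differentials of the $\ol C_I$. The map $\hh d_1$ preserves $\delta$ and raises the height plus twice the polynomial degree, so it is locally nilpotent. We obtain a differential $\tilde\partial$ on $C_R(\DD)$.

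\begin{lemma}\label{lem:short}
The only nonzero components of $\tilde\partial$ are
\[
\tilde\partial_{T,T}=\Gamma_T+\sum_j(\omega_j\eta_j+s_jB_j),\qquad
\tilde\partial_{T,T'}=-\pp(Z_a\hh Z_r+Z_r\hh Z_a)\ii\quad\text{for exchanges.}
\]
In the second formula only the constant terms of $E$ and $F$ contribute. The operator $B_j$ is constant, and is the same as in the cube over the single crossing $j$, with the others resolved as in $T$.
\end{lemma}

\begin{proof}
Consider a term with $f$ forward steps, $b$ backward steps, and polynomial degree $b+k$. It has $\delta$-degree $(f-b)/2+b+k$ by \eqref{eq:deltaz}, so $f+b+2k=2$. The terms with $k=1$ give $\Gamma_T$, $\omega_j\eta_j$ and $-s_j\pp\eta_j\Pi_j\ii$. Two steps at the same crossing give the rest of $s_jB_j$. Two steps at different crossings form an exchange.
\end{proof}

\section{The differential}\label{sec:diff}

\subsection{The diagonal terms}
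Resolve all crossings except $j$ as in $T$. This gives an unknot, with a potential $W^j$ in which the terms of $W_T$ at $j$ are replaced by $-u_1u_3-u_2u_4$. Its reduced cube is $\Cl(\eta_j)\otimes S_T\otimes R$, with differential
\begin{equation}\label{eq:dj}
\partial^j=\Gamma_T+\omega_j\eta_j+s_jB_j .
\end{equation}
The vector $\rho_j$ lies in the radical of $W^j$. Away from $j$ this follows from the definition of $\kappa$. At $j$ the equations are $y_{e_1}=u_3$, $y_{e_3}=u_1$, $x_{e_2}=u_4$ and $x_{e_4}=u_2$, and they follow from $\kappa_{e_1}\kappa_{e_3}=\kappa_{e_2}\kappa_{e_4}$. Substitution also gives $s_j(\rho_j)=1$. Propositions \ref{prop:cube} and \ref{prop:unknot} imply $\partial^j(\rho_j)=0$. Solving for $B_j$ gives \eqref{eq:diag}.

\subsection{Resolutions with two circles}

\begin{lemma}\label{lem:acyclic}
If $\DD_J$ has two circles, then $\ol C_J$ is acyclic over any field in which $w_J\ne1$.
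\end{lemma}

\begin{proof}
Choose a crossing between the circles. After extending the field, choose $\ep$ there so as to realize the given holonomy. Proposition \ref{prop:cube} gives an exact triangle relating two copies of $\ol C_J$ to two copies of each of two unknot complexes. Thus $\dim H(\ol C_J)\le2^M$. The Euler characteristic with respect to $\delta$ does not depend on the weights, and is zero by (G1). Each $\delta$-degree therefore has dimension at most $2^{M-1}$, and Proposition \ref{prop:unlink}(2) finishes the proof.
\end{proof}

Hence $\ol C_J$ is contractible over the Laurent ring of the holonomies once $1-w_J$ is inverted. We need the pole of a contraction along $w_J=1$.

Consider steps $T\to J\to T'$ between trees, with forms $\ell_{(1)},\ell_{(2)}$, and let $a$ be the crossing of the adding step. Let $\A$ be the Laurent ring over $\Z$ on all the holonomies involved, taken to be independent. We allow $T=T'$, in which case the initial and final holonomies at $a$ are independent. Let $\OO$ be the localization of $\A$ at the prime $(1-w_J)$. Write $\kappa,\kappa'$ for the vectors of the initial and final trees, and $\langle Z\rangle$ for the coefficient of $z_{T'}$ in $Zz_T$.

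If the adding step comes first, define $\nu$ by \eqref{eq:c}. If it comes second, the two values in \eqref{eq:c} agree modulo $1-w_J$, and we take either.

\begin{lemma}\label{lem:pole}
There is a graded contraction $\hh$ of $\ol C_J$ over the fraction field of $\A$ such that $\langle\pp\Theta\hh\Theta'\ii\rangle\in\OO$ and
\[
\ell_{(2)}(\kappa')\,\langle\pp\Theta'\hh\Theta\ii\rangle\in\frac{k_{T'}}{k_T}\,\nu+(1-w_J)\OO .
\]
\end{lemma}

\begin{proof}
Set $y=0$ and work over $\OO[x]$. Cancel units in the evaluated form of $C_J$. This gives an equivalent multigraded complex $C'$ whose differential vanishes modulo $(1-w_J,x)$. By Lemma \ref{lem:gauge}, its generators are graded as in (G1). There are none with $\gr<0$, one generator $z_J$ with $\gr=0$, and one generator $\vartheta$ with $(\gr,A)=(1,0)$.

Transfer $\Theta$ and $\Theta'$ to the small models, where \eqref{eq:Theta} still holds. By \eqref{eq:deltaz},
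\[
d\vartheta=\phi z_J,\qquad \Theta z_T=\gamma z_J,\qquad \Theta'\vartheta=\gamma'z_{T'},\qquad \Theta z_J=\psi(x)z_{T'},
\]
where $\phi,\gamma,\gamma'\in\OO$ and $\psi$ is linear. Build $\hh$ from the equivalence over $\OO$ and a multigraded contraction of $\ol{C'}$ over the fraction field. The latter sends $z_J$ to $\vartheta/\phi$. Modulo $\OO$, the first coefficient in the statement is then zero, since $\Theta'z_T$ has $\gr=-1$. Likewise $\langle\pp\Theta'\hh\Theta\ii\rangle\equiv\gamma\gamma'/\phi$.

Apply $[d,\Theta]=\ell_{(2)}\Theta'$ to $\vartheta$ and put $x=\kappa'$. This gives $-\phi\psi(\kappa')=\ell_{(2)}(\kappa')\gamma'$. It remains to compute $-\gamma\psi(\kappa')$ at $w_J=1$.

At $w_J=1$, the forms $\partial W_J/\partial y_e$ vanish on a plane, spanned by one vector for each circle. This plane contains $\kappa$ and $\kappa'$, and $\ell_{(1)}(\kappa)=\ell_{(2)}(\kappa')=0$. Let $\chi$ be any variable $x_e$ on the clockwise circle of $\DD_J$, or $1$ if there is no such circle. By Lemma \ref{lem:A}, the image of $\x_J$ in $C'$ restricts on the plane to $k\,(\m_J/\chi)z_J$ for a constant $k$.

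At $x=\kappa$, the first $\Theta$ is a chain map. It induces an isomorphism of evaluated complexes, because its composite with the reverse $\Theta$ is the unit $\mu u_3(\kappa)$. So $z_J$ is nonzero in homology there. The same holds at $x=\kappa'$. We may therefore compare coefficients in \eqref{eq:Thetax}, using \eqref{eq:m}, \eqref{eq:norm} and the equations $\lambda u_1=\mu u_3=x_{e_2}$ for the step in question. This shows that $k\ne0$ and, with $e_2$ referring to the crossing $a$, gives
\begin{align*}
\gamma&=\frac{k}{k_T},&\psi(\kappa')&=\frac{k_{T'}}{k}\,\kappa'_{e_2}&&\text{if the adding step is second,}\\
\gamma&=\frac{k}{k_T}\,\frac{\kappa_{e_2}}{\chi(\kappa)},&\psi(\kappa')&=\frac{k_{T'}}{k}\,\chi(\kappa')&&\text{if it is first.}
\end{align*}
In the first line $\kappa'_{e_2}=-\nu$. In the second, take $\chi$ to be whichever of $u_1,u_3$ lies on the inner circle. Then $\kappa_{e_2}\chi(\kappa')/\chi(\kappa)=-\nu$.
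\end{proof}

\subsection{The exchange terms}
For $Z$ a combination of $\Theta$ and $\Theta'$ with left coefficients in $\Cl$, define an operator $\hat Z$ by replacing $\Theta$ with $\ul\ell$ and $\Theta'$ with $1$. By \eqref{eq:local}, this agrees with \eqref{eq:steps}. A step changes $\Gamma_I$ by $\ell'\ul\ell$, so
\begin{equation}\label{eq:hat}
[\Gamma,\hat\Theta]=\ell\,\hat\Theta',\qquad[\Gamma,\hat\Theta']=\ell'\,\hat\Theta,
\end{equation}
exactly as in \eqref{eq:Theta}.

Fix an exchange from $T$ to $T'$ with independent holonomies. For homogeneous maps $Y,Z$ attached to its two steps, set
\[
X(Y,Z)=\pp\big((-1)^{|Y|}Y\hh Z-(-1)^{|Y||Z|+|Z|}Z\hh Y\big)\ii,
\]
computed modulo the variables. The expression in parentheses is a chain map, since $Y$ and $Z$ supercommute. Changing either contraction changes it by a null-homotopic map. So $X$ is independent of choices and compatible with change of coefficients.

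\begin{proposition}\label{prop:exchange}
$X(Y,Z)=(-1)^{|Z|+1}c_{T,T'}\,\iota_{\kappa'}\hat Y\hat Z$.
\end{proposition}

\begin{proof}
Both sides behave in the same way under multiplication of $Y$ or $Z$ by an $\eta_j$. So let $Y,Z\in\{\Theta,\Theta'\}$, and work first over the fraction field.

Modulo quadratic monomials in the variables, all four factorizations are complexes. There $\ii$ and $\pp$ lift to chain maps and $\hh$ lifts to a contraction. The Leibniz rule gives
\begin{equation}\label{eq:Leibniz}
[\Gamma,X(Y,Z)]=-X([d,Y],Z)-(-1)^{|Y|}X(Y,[d,Z]),
\end{equation}
where $X$ is extended $R$-bilinearly. By \eqref{eq:hat}, $X_0(Y,Z)=(-1)^{|Z|+1}\iota_{\kappa'}\hat Y\hat Z$ satisfies the same identity.

The forms $\ell'$ involve only $y$. Hence $X(\Theta',\Theta')$ anticommutes with all contractions, and it is determined by its value on the top exterior power in $S_T$. It lowers $\gr$ by one, so that value has degree $M-2$. It is also killed by both $\iota_\kappa$ and $\iota_{\kappa'}$, which leaves a one-dimensional space of possibilities. Thus $X(\Theta',\Theta')=c\,\iota_{\kappa'}$ for some scalar $c$. Since $\ell_a'$ and $\ell_r'$ are linearly independent, \eqref{eq:Leibniz} now gives $X=cX_0$ in the other three cases.

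Write $c=f\,c_{T,T'}$, $w_1=w_{T\setminus r}$ and $w_2=w_{T\cup a}$. Consider a height one prime of $\A$ other than $(1-w_1)$ and $(1-w_2)$. By Lemma \ref{lem:acyclic}, $X$ is regular there. The vectors $\kappa,\kappa'$ are independent modulo the prime, because $\ell_a(\kappa')\ne0$. So $c$ is regular there.

Suppose $c$ vanished there. Over an algebraic closure of the residue field, choose parameters $\ep$ realizing the holonomies at $a$ and $r$. Insert a type A crossing at $a$ and a type B crossing at $r$. The result is a nonalternating two-crossing diagram of the two-component unlink. By Proposition \ref{prop:cube} and Lemma \ref{lem:short}, its homology $H(\ol G)$ would have dimension $2^{M-1}$ in each of two $\delta$-degrees. This contradicts both (1) and (2) of Proposition \ref{prop:unlink}, one of which applies.

Finally, apply Lemma \ref{lem:pole} to $\langle X(\Theta',\Theta)\rangle=-c\,\ell_{(1)}(\kappa')$, for each order of the two steps. It gives $f=k_{T'}/k_T$ along $w_1=1$ and along $w_2=1$. So $f$ is a unit at every height one prime, and is a signed monomial. Since $k_{T'}/k_T$ is a positive rational number, it must be $1$. Then $f$ is a power of $w_1$ and also a power of $w_2$. These monomials are independent, so $f=1$.
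\end{proof}

The maps $Z_a,Z_r$ are odd, so Lemma \ref{lem:short} and Proposition \ref{prop:exchange} give \eqref{eq:off}. Thus $\tilde\partial=\partial$.

\section{The Alexander operator}\label{sec:alex}

\subsection{Changing the parameters}
Let $\ep'$ differ from $\ep$ at $j$ by the factors $\alpha,\beta$. In type A let $\Delta=1$. In type B let $\Delta$ multiply $b_1,b_2,b_3,b_4$ by $1,\alpha^{-1},\beta\alpha^{-1},\beta$. In both cases $\Delta$ is an isomorphism from the old local factorization to the new one, and it commutes with evaluation. Hence $(g')^{-1}\Delta g$ is an isomorphism of cubes commuting with the maps $\Psi$.

This isomorphism equals $\Delta+K$, where $K=\xi(E'-E)$ in type A and $K=\xi(F\Delta-\Delta F)$ in type B. In the bases \eqref{eq:basis},
\[
K=(1-\alpha)\Theta+\alpha\ep_2(1-\beta)\eta\Theta'\quad\text{(type A)},\qquad
K=(1-\alpha)\ep_4\Theta-(1-\beta)\eta\Theta'\quad\text{(type B)},
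\]
with $\Theta,\Theta'$ belonging to the transport step. So $\hat K$ is the operator of Section \ref{sec:def}.

\begin{proposition}\label{prop:J}
The chain map $\tilde\JJ=\pp_\infty(\Delta+K)\ii_\infty$ equals $\JJ$.
\end{proposition}

\begin{proof}
Count degrees as in Lemma \ref{lem:short}. The only terms are the constant term of $\pp\Delta\ii$, and terms with $K$ and exactly one other step. When that step is at $k\ne j$, we get $-\pp(Z_k\hh K+K\hh Z_k)\ii=X(Z_k,K)$. Since $K$ is even, Proposition \ref{prop:exchange} gives \eqref{eq:Joff}.

The diagonal component is $\tilde\JJ_{T,T}=\pp\Delta\ii-\pp Z_{(2)}\hh Z_{(1)}\ii$. It is the same as in the cube over the single crossing $j$. Let $\A$ be the Laurent ring over $\Z$ in $\ep_1,\ep_2,\alpha,\beta$ and the holonomies at the other crossings. The two-circle resolution $J$ in this cube has two values of $w_J$, from $\ep$ and from $\ep'$. Let $w$ be the one that occurs along our path, and $w'$ the other. By Lemma \ref{lem:acyclic}, $\tilde\JJ_{T,T}$ is regular away from $w=1$. It is invertible away from $w=1$ and $w'=1$, where it intertwines the old and new differentials \eqref{eq:dj}.

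\emph{The two maps are proportional.} On the subspace $s=s'=0$, both $Z_{(1)}$ and $Z_{(2)}$ supercommute with $d+\omega\eta$. For the forward step this holds because it commutes with $H$. For $K$ it is the backward component of the chain map equation for $\Delta+K$. By \eqref{eq:hat}, $\hat Z_{(1)}$ and $\hat Z_{(2)}$ supercommute there with $\Gamma+\omega\eta$. So $\JJ_{T,T}$ also intertwines the differentials \eqref{eq:dj} on that subspace.

Both differentials vanish on the radical of $W^j$, which does not depend on the parameters at $j$. If $j\notin T$, the radical is spanned by two vectors whose nonzero coordinates at $j$ are $(u_1,u_2)=(1,\zeta)$ and $(u_3,u_4)=(\zeta,1)$, for a unit $\zeta$. The values of $s$ on them have ratio $\ep_1\ep_2$. If $j\in T$, the same holds with the indices $2$ and $4$ interchanged. Over the fraction field, $s$ and $s'$ are therefore independent on the radical, and $\JJ_{T,T}$ intertwines the differentials everywhere.

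By Proposition \ref{prop:unknot}, the operators $\partial^j(\rho)$ generate a matrix algebra of size $2^{M-1}$ in $\Cl(\eta)\otimes\operatorname{End}S_T$. Its centralizer has dimension two and contains the odd element $\eta\otimes(-1)^{\gr}$. The even part of the centralizer thus consists of scalars. Hence $\tilde\JJ_{T,T}=f\JJ_{T,T}$ for a rational function $f$.

\emph{The factor is one.} Expand the two steps in $\Theta,\Theta'$ and compare the coefficients $\langle\,\cdot\,\rangle$. We have $\ell_{(1)}+\ell_{(2)}=(\tau-\tau')u$, where $u=u_1$ if $j\notin T$ and $u=u_3$ if $j\in T$. Along $w=1$ we have $\ell_{(2)}(\kappa')=0$, and therefore
\[
\frac{\tau^*\ell_{(1)}(\kappa')}{\tau'-\tau}=-\tau^*u(\kappa')=\nu .
\]
Lemma \ref{lem:pole} now shows that $f$ is regular and equal to $1$ along $w=1$.

Next, $\ell_{(1)}\wedge\ell_{(2)}$ is a unit times $(\tau-\tau')\,u_1\wedge u_3$. Also $\kappa'$ may be taken to equal $\kappa$ on one arc of $\DD_T$ and $(\tau'/\tau)^{\pm1}\kappa$ on the other. On $S_T$, then, $\iota_{\kappa'}$ is $\tau-\tau'$ times an operator that is nonzero modulo every prime. It follows that the components of $\ell_{(2)}(\kappa')\JJ_{T,T}$ of exterior degrees $1$ and $-1$ are $1-\alpha$ and $1-\beta$ times such operators. These two factors are coprime, so $f$ has no poles, and $f\in\A$.

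A prime factor of $f$ must divide $1-w'$ or $\tau-\tau'$, since elsewhere $\JJ_{T,T}$ is regular and $\tilde\JJ_{T,T}$ is invertible. Both of these elements are irreducible, and both vanish where $w=\alpha=\beta=1$. But $f=1$ there. So $f$ is a unit, and hence a power of $w$.

Finally, put $\beta=1$ and let $\alpha\to1$. Then $\tilde\JJ_{T,T}$ becomes the identity, while $\ell_{(1)}\to-\ell_{(2)}$ and \eqref{eq:Jdiag} give $\langle\JJ_{T,T}\rangle\to\pm1$. The power of $w$ is therefore trivial.
\end{proof}

\subsection{Rescaling}
Define an operator $\tilde\Sigma$ on the cube as follows. It multiplies each variable $u$ by $t_u$, and multiplies $p_1,q_2,p_3,q_4$ by $t_{u_1},t_{u_2},t_{u_3},t_{u_4}$. It fixes the other $p_i,q_i$, the $b_i$ and the $\xi$'s. On states it acts by $t^A$, where $A$ is an integral lift of the relative Alexander grading of the link obtained from $L$ by giving every crossing type A.

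This operator commutes with the contribution of each rectangle and with $F$, and it carries $E(\ep)$ to $E(t\ep)$. So it is an isomorphism from the cube for $\ep$ to the cube for $t\ep$. It respects the kernels of evaluation. The induced map on $G$ multiplies each state by a monomial in $t$ and commutes with each rectangle. Since rectangles determine the relative Alexander grading,
\begin{equation}\label{eq:Sigma}
\Psi\tilde\Sigma=t^{A+\mathrm{const}}\,\Psi ,
\end{equation}
where $A$ now refers to $L$.

\begin{lemma}\label{lem:Sigma}
The map $\pp_\infty\tilde\Sigma\ii_\infty$ is $\Sigma$ times a monomial in $t$.
\end{lemma}

\begin{proof}
By the degree count, it is the sum of the maps induced on the $H(\ol C_T)$. These commute with the $\eta_j$ and intertwine the operators $\Gamma_T$. They therefore agree with $\Sigma$ up to the scalar by which they multiply $z_T$.

By \eqref{eq:basis}, $\tilde\Sigma$ multiplies the factor of $\x_T$ at $j$ by $t_{u_1}t_{u_2}$ if $j\notin T$, and by $t_{u_1}$ if $j\in T$. So it multiplies $\x_T$ by $\prod_{j\in T}t_{u_2}^{-1}$ times a monomial independent of $T$. The same is true of $\m_T$, by \eqref{eq:m} and the equality $t_{x_{e_2}}=t_{u_2}^{-1}$. By \eqref{eq:norm}, the scalar is a monomial independent of $T$.
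\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For the subdivided diagram, $\Psi\ii_\infty$ is an equivalence from $(C_R(\DD),\partial)$ to $\Cl\otimes G$. By Proposition \ref{prop:J}, Lemma \ref{lem:Sigma} and \eqref{eq:Sigma}, it carries the chain map $\cA$ to $t^{A+\mathrm{const}}$, up to homotopy.

Label the markings $O$ and $X$ according to the orientation of $L$. Set every $X$ variable on $L_i$ equal to $V_i$, and every $O$ variable of $L_i$ at a crossing equal to $U_i$. Keep the $O$ variables at bivalent vertices, but restrict scalars to $\K[U_1,V_1,\dots,U_l,V_l]$.

Then $G$ becomes the quotient of $\CFL(L)\otimes\K$ by $m_i-1$ differences of $O$ variables on each $L_i$. Differentiating $d^2=W$ with respect to the $X$ variables shows that these differences are null-homotopic. The quotient by each difference is equivalent to its mapping cone, and so contributes a tensor factor $Y_i$.

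On the other side, consider a bivalent vertex from $e$ to $e'$. Erasing it leaves one edge with variables $x_e,y_{e'}$. The form $\varphi=x_e-x_{e'}$ vanishes on every $\kappa_T$, and every $\rho_j$ has equal coordinates on $e$ and $e'$. The formulas of Section \ref{sec:def} thus express the model as the tensor product of the model without the vertex and the factorization
\[
\big(\Lambda(\varphi),\ (x_e-x_{e'})\,\partial/\partial\varphi+(y_e-y_{e'})\,\ul\varphi\big).
\]
The maps $\JJ$ act trivially on this factor, and $\Sigma$ acts by rescaling. After our specialization one of the two coefficients is zero. The other is a free variable, whose action we have forgotten. So the factor is equivalent to the ground ring, with $\cA$ acting by a monomial in $t$. Erasing all bivalent vertices leaves $C(\DD)$.

Modulo $2$, the element $\eta_j=\xi_j$ is central, and all our maps are linear over it. We may therefore set it equal to $1$.
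\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:graded}]
Each $\delta$-degree is finite-dimensional. Hence $C(\DD)\otimes\F=\bigoplus C_{\mathbf a}\oplus C'$, where $C'$ collects the other primary components of $\cA$. Since $\cA U_i=t_i^{-1}U_i\cA$ and $\cA V_i=t_iV_i\cA$, both summands are subcomplexes over the polynomial ring, and the first is multigraded.

Modulo the variables, $\Phi$ induces an isomorphism on homology that preserves eigenvalues. So $\ol{C'}$ is acyclic. Moreover, the eigenvalue-preserving component of $\Phi$ on $\bigoplus C_{\mathbf a}$ is a graded chain map inducing the same isomorphism. Lemma \ref{lem:cancel} shows that its cone and $C'$ are contractible.
\end{proof}

\section{One generator per tree}\label{sec:nogo}

Recall from \cite{Kau,OSzAlt} how a marked edge turns a spanning tree into a Kauffman state. Direct the tree and its dual away from the two regions along the marked edge. Each crossing then marks the region at the head of its edge. The Alexander grading is a sum of local weights. With both strands pointing up, the side corners have weight zero. The top and bottom corners have opposite weights $\pm\frac12$, which change sign with the crossing.

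\begin{proof}[Proof of Proposition \ref{prop:nogo}]
Let $\DD_0$ be the closure of $\sigma_1\sigma_2\sigma_1^{-1}\sigma_2$, which is an unknot. Color white the bigon between the crossings $\sigma_1^{\pm1}$. The black graph has vertices $u,v,z$. It has edges $e,g$ from $u$ to $v$, coming from $\sigma_1^{\pm1}$, and edges $f_1=uz$ and $f_2=zv$. Let $w_e,w_g$ be the white triangles adjacent to $e,g$. Mark the edge between $u$ and the white bigon.

The corners of $e$ and $g$ in $v$ have the same weight $c=\pm\frac12$. The corners $(f_2,w_e)$ and $(f_1,w_g)$ have a weight $c'=\pm\frac12$, while $(f_1,w_e)$ and $(f_2,w_g)$ have weight $-c'$. The white corners of $e,g$ and the black corners of $f_1,f_2$ have weight zero. The five trees therefore have gradings
\[
A(ef_1)=A(gf_2)=c+c',\qquad A(ef_2)=A(gf_1)=c-c',\qquad A(f_1f_2)=0 .
\]
Exactly two of them, $T_1$ and $T_2$, have nonzero grading, and these two have no edge in common. So no exchange involving either of them preserves $A$.

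Let $\DD$ be the connected sum of two copies of $\DD_0$ along the marked edges, and mark any edge of $\DD$. By symmetry we may suppose that it belongs to the first summand. A state of $\DD$ is then a pair of states, the second taken with the marking above. Alexander gradings add, and every exchange takes place within one summand.

A differential as in the statement thus splits into three blocks, according to whether the second state is $T_1$, $T_2$ or neither. The blocks have the odd dimensions $5$, $5$ and $15$, so each has nonzero homology.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BL} J.~A. Baldwin and A.~S. Levine, \emph{A combinatorial spanning tree model for knot Floer homology}, Adv. Math. \textbf{231} (2012), 1886--1939.
\bibitem{BLS} J.~A. Baldwin, A.~S. Levine and S.~Sarkar, \emph{Khovanov homology and knot Floer homology for pointed links}, J. Knot Theory Ramifications \textbf{26} (2017).
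\bibitem{Jae} T.~C. Jaeger, \emph{A remark on Roberts' totally twisted Khovanov homology}, J. Knot Theory Ramifications \textbf{22} (2013).
\bibitem{Kau} L.~H. Kauffman, \emph{Formal knot theory}, Princeton University Press, 1983.
\bibitem{Man} C.~Manolescu, \emph{An unoriented skein exact triangle for knot Floer homology}, Math. Res. Lett. \textbf{14} (2007).
\bibitem{MOS} C.~Manolescu, P.~Ozsv\'ath and S.~Sarkar, \emph{A combinatorial description of knot Floer homology}, Ann. of Math. \textbf{169} (2009).
\bibitem{MOST} C.~Manolescu, P.~Ozsv\'ath, Z.~Szab\'o and D.~Thurston, \emph{On combinatorial link Floer homology}, Geom. Topol. \textbf{11} (2007).
\bibitem{Nahm1} G.~Nahm, \emph{An unoriented skein exact triangle in unoriented link Floer homology}, arXiv:2501.01047.
\bibitem{Nahm2} G.~Nahm, \emph{Spectral sequences in unoriented link Floer homology}, arXiv:2505.01914.
\bibitem{OSzAlt} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Heegaard Floer homology and alternating knots}, Geom. Topol. \textbf{7} (2003).
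\bibitem{OSzKnot} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Holomorphic disks and knot invariants}, Adv. Math. \textbf{186} (2004).
\bibitem{OSzLink} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Holomorphic disks, link invariants and the multi-variable Alexander polynomial}, Algebr. Geom. Topol. \textbf{8} (2008).
\bibitem{OSzCube} P.~Ozsv\'ath and Z.~Szab\'o, \emph{A cube of resolutions for knot Floer homology}, J. Topol. \textbf{2} (2009).
\bibitem{OSzMatch} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Algebras with matchings and knot Floer homology}, arXiv:1912.01657.
\bibitem{OST} P.~Ozsv\'ath, Z.~Szab\'o and D.~Thurston, \emph{Legendrian knots, transverse knots and combinatorial Floer homology}, Geom. Topol. \textbf{12} (2008); arXiv:math/0611841.
\bibitem{Ras} J.~Rasmussen, \emph{Floer homology and knot complements}, Ph.D. thesis, Harvard University, 2003.
\bibitem{Sar} S.~Sarkar, \emph{A note on sign conventions in link Floer homology}, Quantum Topol. \textbf{2} (2011).
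\bibitem{Wong} C.-M.~M. Wong, \emph{Grid diagrams and Manolescu's unoriented skein exact triangle for knot Floer homology}, Algebr. Geom. Topol. \textbf{17} (2017).
\bibitem{Zem} I.~Zemke, \emph{Quasistabilization and basepoint moving maps in link Floer homology}, Algebr. Geom. Topol. \textbf{17} (2017).
\bibitem{Zib} C.~Zibrowius, \emph{Peculiar modules for 4-ended tangles}, J. Topol. \textbf{13} (2020).
\end{thebibliography}

\end{document}
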